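\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\1}{\mathbf 1}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

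\title{On Hecke translates of the winding element modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the linear relations satisfied, modulo a prime, by the Hecke translates $T_ne$ of the winding element $e=\{\infty,0\}$ in the homology of $X_0(N)$. We prove that $T_1e,\dots,T_De$ are linearly independent modulo every prime whenever $D\leq c\sqrt N$, with $c>0$ absolute. The range previously available in positive characteristic was $D\ll N^{1/6}$, for prime powers $N$. More generally, the modular symbols of denominator at most $c\sqrt N$ are part of an integral basis, and this statement is optimal up to the value of $c$.

For prime $N$ we go past the square root: for all $X\leq N^{2/3}$, the first $X$ translates span a space of dimension $\gg X/(\log X)^2$ over any field.

We give applications to Fourier coefficients of cusp forms of analytic rank zero, to torsion points of elliptic curves, to central $L$-values modulo a prime, and to modular symbols of higher weight.
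\end{abstract}

\maketitle

\section{Introduction}

Kamienny~\cite{Kam} reduced the problem of bounding the prime torsion of elliptic curves over number fields of degree $d$ to a property of linear independence of the first Hecke operators. Since Merel's proof of uniform boundedness~\cite{Mer}, this property has been studied in the following form. Let
$$H=H_1(X_0(N),\mathrm{cusps};\Z),$$
let $\{x,y\}\in H$ be the class of the geodesic joining two points of $\mathbb P^1(\Q)$, and let $e=\{\infty,0\}$ be the \emph{winding element}. Its Hecke translates are
\begin{equation}\label{eq:hecke}
T_ne=\sum_{\substack{ad=n\\(a,N)=1}}\zeta_d,\qquad\text{where}\quad \zeta_d:=\sum_{0\leq j<d}\{\infty,j/d\}.
\end{equation}
Given a field $F$, one asks for which $D$ the classes $T_1e,\dots,T_De$ are linearly independent in $H\otimes F$.

The known answers depend on the characteristic. Over $\Q$, and for large prime $N$, Merel obtained independence for $D\leq N^{1/8-\varepsilon}$, and VanderKam~\cite{Van} for $D\leq N^{1/2-\varepsilon}$; see~\cite{BM} for higher weights. VanderKam's argument is analytic and says nothing modulo a given prime $\ell$. Yet independence modulo $\ell$ is what produces a formal immersion in characteristic $\ell$, and effective bounds for torsion are obtained by taking $\ell$ small. In positive characteristic, the best range we know of is due to Parent~\cite{Par}: it is $D\ll N^{1/6}$, for $N$ a prime power.

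Our aim is to close the gap between these two exponents, and to show that the rank continues to grow beyond the square root.

\subsection{Indices below the square root}

Our first result gives the exponent $1/2$ in every characteristic and at every level, without the $\varepsilon$.

\begin{theorem}\label{th:hecke}
There is an absolute, effectively computable constant $c>0$ such that, for all integers $N\geq1$ and $1\leq D\leq c\sqrt N$, the classes $T_1e,\dots,T_De$ are part of a $\Z$-basis of $H$. Equivalently, they are linearly independent in $H\otimes F$ for every field $F$.
\end{theorem}

In fact the individual symbols occurring in~\eqref{eq:hecke} are independent, and so are all their lifts to a congruence cover. Let $\cF_D$ be the set of rationals in $[0,1)$ of denominator at most $D$. We view all groups inside $\mathrm{PSL}(2,\Z)$, and write $H(\Gamma)=H_1(X_\Gamma,\mathrm{cusps};\Z)$.

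\begin{theorem}\label{th:symbols}
Let $\Gamma\subset\Gamma_0(N)$ be a congruence subgroup, and let $1\leq D\leq c\sqrt N$. Then the family
$$\{g\infty,gr\}\qquad(g\in\Gamma\backslash\Gamma_0(N),\ r\in\cF_D)$$
is part of a $\Z$-basis of $H(\Gamma)$.
\end{theorem}

The range in Theorem~\ref{th:symbols} is optimal up to the value of $c$, since $\#\cF_D\sim3D^2/\pi^2$ while $H$ has rank $N/6+O(1)$ for prime $N$. Over function fields, the square-root range was reached by Armana~\cite{Arm} through an explicit basis of modular symbols.

Like Merel and Parent, we detect independence by means of paths which meet the given cycles in a controlled way. They construct these paths by solving a congruence in short intervals. We obtain them from a connectedness statement: we remove from the modular curve a region containing all the symbols under consideration, and use Selberg's eigenvalue bound to show that what remains is connected.

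\subsection{Indices beyond the square root}

When $D$ is much larger than $\sqrt N$, the symbols $\{\infty,r\}$ with $r\in\cF_D$ satisfy many relations, and the argument above is not available. A substantial part of the sums $\zeta_d$ nevertheless remain independent.

\begin{theorem}\label{th:rank}
Let $N$ be prime and $2\leq X\leq N^{2/3}$. For every field $F$, the classes $T_ne$ with $n\leq X$ span a subspace of $H\otimes F$ of dimension
$$\gg\frac{X}{(\log X)^2},$$
with an absolute implied constant.
\end{theorem}

The proof rests on an exact formula for an intersection number (Proposition~\ref{pr:formula}), which is the sum of a quasi-periodic term and of a signed count of divisors. This is a variant of the intersection formula of Merel~\cite{Mer}. Quasi-periodic terms of the same kind, attached to a small auxiliary modulus, were used by Oesterl\'e for bounded $D$; see~\cite{DKSS}. Here we eliminate them, and take the independence from the divisor count.

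We do not determine the true order of magnitude in either Theorem~\ref{th:hecke} or Theorem~\ref{th:rank}. Over $\Q$ and for prime $N$, the Hecke module generated by $e$ has dimension $\asymp N$; see~\cite{IS}. Modulo $\ell$, our lower bound stops at $N^{2/3}/(\log N)^2$.

\subsection{Applications}

\subsubsection{Cusp forms of analytic rank zero}

For prime $N$, let $S^e(N)$ be the span of the newforms $f\in S_2(\Gamma_0(N))$ with $L(f,1)\neq0$. The first coefficients of an integral form in this space can be prescribed freely.

\begin{corollary}\label{co:forms}
Let $N$ be prime and $1\leq D\leq\frac c2\sqrt N$. For any integers $a_1,\dots,a_D$, there is a form in $S^e(N)$ with integral Fourier coefficients whose expansion begins with $a_1q+\dots+a_Dq^D$.
\end{corollary}

\subsubsection{Torsion points}

The exponential dependence on $d$ in the bounds of Oesterl\'e and Parent reflects the size of the residue fields above a fixed prime $\ell$. The other case of their argument is governed by Kamienny's criterion, and there Theorem~\ref{th:hecke} replaces Parent's $d^6$ by $d^2$.

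\begin{corollary}\label{co:torsion}
Let $\ell$ be an odd prime, $K$ a number field of degree $d$, and $E/K$ an elliptic curve with bad reduction at every place above $\ell$. If $E(K)$ has a point of prime order $p$, then either $p<4d^2/c^2$, or $p$ divides $\ell(\ell^{2f}-1)$ for the residue degree $f$ of some place above $\ell$.
\end{corollary}

\subsubsection{Central values modulo a prime}

Fix an isomorphism $\overline\Q_\ell\simeq\C$, and let $\cO=\overline\Z_\ell$. For a newform $f$, let $\Omega_f$ be a generator of the $\cO$-module spanned by the periods of $2\pi if(z)\,dz$ over the classes in $H_1(X_0(N),\Z)$ fixed by complex conjugation.

\begin{corollary}\label{co:values}
Let $N$ be a sufficiently large prime, and let $\ell$ be any prime not dividing the discriminant of the Hecke algebra acting on $H$. Then $L(f,1)/\Omega_f$ is a unit of $\cO$ for $\gg N^{2/3}/(\log N)^2$ newforms $f\in S_2(\Gamma_0(N))$, uniformly in $\ell$.
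\end{corollary}

\subsubsection{Higher weights}

Let $k\geq2$ be even. Let $V$ be the group of homogeneous polynomials of degree $k-2$ in $\Z[X,Y]$, on which a matrix $\mat\alpha\beta\gamma\delta$ acts by $P\mapsto P(\delta X-\beta Y,-\gamma X+\alpha Y)$. Let $\mathbb M$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$, with $\{x,y\}=(y)-(x)$. The lattice $H_k(N)$ of modular symbols of weight $k$ is the torsion-free quotient of the coinvariants $(\mathbb M\otimes V)_{\Gamma_0(N)}$. Its winding elements, which compute the critical values, are
$$e_j=\{\infty,0\}\otimes X^jY^{k-2-j}\qquad(0\leq j\leq k-2).$$

\begin{corollary}\label{co:weight}
For all $N$, $k$, $j$ and $1\leq D\leq c\sqrt N$, the classes $T_1e_j,\dots,T_De_j$ are part of a $\Z$-basis of $H_k(N)$.
\end{corollary}

The range does not depend on the weight.

\section{Modular symbols of small denominator}

This section sets up the linear forms used throughout the paper, and proves Theorems~\ref{th:hecke} and~\ref{th:symbols}.

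\subsection{Notations}

Let $\HH$ be the upper half-plane, and let $U$ be the group of integer translations. We write $(x,y)$ for the oriented geodesic from $x$ to $y$. The denominator of $\infty$ is taken to be $0$. A \emph{Farey triangle} is a translate under $\mathrm{PSL}(2,\Z)$ of the ideal triangle with vertices $0,1,\infty$. Two such triangles are \emph{adjacent} if they share a side.

By Manin's presentation~\cite{Man}, for $\Gamma$ of finite index, $H(\Gamma)$ is the torsion-free quotient of $\mathbb M_\Gamma$. A homomorphism $H(\Gamma)\to\Z$ is therefore the same as a $\Gamma$-invariant integer-valued function of the pair $x,y$ which respects the relation $\{x,y\}+\{y,w\}+\{w,x\}=0$.

\subsection{Crossing numbers}

For distinct $x,y\in\mathbb P^1(\Q)$, let $\epsilon_{x,y}(z)$ be $\frac12$ if $z$ lies to the left of $(x,y)$, and $-\frac12$ if it lies to the right. Put $\epsilon_{x,x}=0$. If $z,z'\in\HH$ lie on no $\Gamma$-translate of $(x,y)$, we define
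\begin{equation}\label{eq:cr}
\cro_\Gamma(z,z';x,y):=\sum_{g\in\Gamma}\big(\epsilon_{gx,gy}(z')-\epsilon_{gx,gy}(z)\big).
\end{equation}
This is the signed number of translates of $(x,y)$ crossed by any path from $z$ to $z'$. A path which crosses $(\infty,r)$ in the direction of increasing real part contributes $+1$.

The sum is finite. Indeed, a geodesic or an ideal triangle with rational vertices meets finitely many Farey triangles, as does a compact subset of $\HH$, and each Farey triangle has a finite stabilizer. The quantity~\eqref{eq:cr} is additive under concatenation of paths, and is unchanged when an element of $\Gamma$ is applied to both $z$ and $z'$.

The next lemma is the usual intersection pairing, written in $\HH$ so that elliptic points need no separate treatment. Call $z\in\HH$ \emph{generic} if it lies on no geodesic with both ends in $\mathbb P^1(\Q)$.

\begin{lemma}\label{le:pairing}
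For each $\gamma\in\Gamma$, there is a homomorphism $\Phi:H(\Gamma)\to\Z$ such that
$$\Phi(\{x,y\})=\cro_\Gamma(z,\gamma z;x,y)$$
whenever $z$ lies on no $\Gamma$-translate of $(x,y)$.
\end{lemma}

\begin{proof}
The right-hand side does not depend on $z$, because the crossing numbers from $z$ to $z'$ and from $\gamma z$ to $\gamma z'$ are equal. We may thus take $z$ generic. The expression is $\Gamma$-invariant and antisymmetric in $x,y$. If $x,y,w$ are the vertices of a positively oriented ideal triangle $t$, then
$$\epsilon_{x,y}+\epsilon_{y,w}+\epsilon_{w,x}=\tfrac12+\1_t$$
at generic points. The three crossing numbers therefore add up to
$$\sum_{g\in\Gamma}\1_{gt}(\gamma z)-\sum_{g\in\Gamma}\1_{gt}(z)=0.\qedhere$$
\end{proof}

\subsection{Connectedness of the outer region}

For $M\geq3$, the group $\Gamma(M)$ acts freely on the Farey triangles and on their sides. We use the following known expansion property.

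\begin{proposition}[Selberg]\label{pr:selberg}
There is an absolute, effectively computable $\eta>0$ such that for all $M\geq3$, any set $\cC$ consisting of at most half of the triangles of $\Gamma(M)\backslash\HH$ shares at least $\eta\,\#\cC$ sides with triangles outside $\cC$.
\end{proposition}

Indeed, the bound $\lambda_1\geq3/16$ of~\cite{Sel} implies that the Cayley graphs of $\mathrm{PSL}(2,\Z)/\Gamma(M)$, with respect to any fixed finite generating set, form a family of expanders~\cite[Sections~4.3--4.4]{Lub}. Take the standard generators $\sigma,\tau$ of orders $2$ and $3$. The triangles are the cosets of $\langle\tau\rangle$ and their sides are the edges labelled $\sigma$, which gives the statement above.

We now fix
$$K:=\lfloor1/\eta\rfloor+1,\qquad c:=\frac1{2(K+1)},\qquad R:=\tfrac12\sqrt N,$$
and an integer $1\leq D\leq c\sqrt N$, so that $(K+1)D\leq R$. For $Y\geq1$, let $\cP_Y$ be the set of Farey triangles whose three vertices have denominators at most $Y$. It is invariant under $U$. The union $\Omega$ of the triangles of $\cP_D$ is the region lying above the arcs which join consecutive rationals of denominator at most $D$. We call these the \emph{boundary arcs}.

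\begin{lemma}\label{le:disjoint}
The sets $g\cP_R$, for $g\in\Gamma_0(N)/U$, are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that $t$ and $gt$ both belong to $\cP_R$. Write a side of $t$ as $(A\infty,A0)$ with $A\in\mathrm{SL}(2,\Z)$. The bottom rows of $A$ and of $gA$ have entries at most $R$ in absolute value. Hence the lower left entry of $g=(gA)A^{-1}$ is at most $2R^2<N$ in absolute value. It is a multiple of $N$, so it vanishes, and $g\in U$.
\end{proof}

We call a triangle \emph{inner} if it belongs to $g\cP_D$ for some $g\in\Gamma_0(N)$, and \emph{outer} otherwise. By Lemma~\ref{le:disjoint}, the triangles of $\cP_R\smallsetminus\cP_D$ are outer.

\begin{proposition}\label{pr:connected}
Let $M\geq3$ be a multiple of $N$, and let $t,t'$ be outer triangles. Then there are $\gamma\in\Gamma(M)$ and a chain of successively adjacent outer triangles leading from $t$ to $\gamma t'$.
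\end{proposition}

\begin{proof}
Consider a boundary arc, with ends $x=a/b<y=a'/b'$. We have $b,b'\leq D<b+b'$. Let
$$y_m=\frac{ma+a'}{mb+b'}\qquad(0\leq m\leq K).$$
The \emph{fan} of the arc is the set of $K$ Farey triangles with vertices $x,y_{m-1},y_m$, for $1\leq m\leq K$. They form a chain, whose first member is the triangle immediately below the arc. Since $D<mb+b'\leq(K+1)D\leq R$ for $1\leq m\leq K$, they belong to $\cP_R\smallsetminus\cP_D$, and so they are outer.

This construction commutes with $U$, and we extend it by equivariance to the translates of the boundary arcs under $\Gamma_0(N)$. The fans of distinct arcs are disjoint. For two arcs of the same translate of $\Omega$, this is because they lie in disjoint hyperbolic half-planes. For arcs of different translates, it follows from Lemma~\ref{le:disjoint}. As $\Gamma(M)$ acts freely on the arcs, in $\Gamma(M)\backslash\HH$ each fan still consists of $K$ distinct triangles, and the fans of distinct arcs are still disjoint.

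Let $\cC$ be a connected component, for adjacency, of the set of outer triangles of $\Gamma(M)\backslash\HH$. A side shared by $\cC$ and its complement separates an outer triangle from an inner one. It is therefore a translate of a boundary arc, and its whole fan is contained in $\cC$. The number of such sides is thus at most
$$\#\cC/K<\eta\,\#\cC.$$
By Proposition~\ref{pr:selberg}, $\cC$ contains more than half of all the triangles. Hence there is only one component, and we conclude by lifting a chain to $\HH$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:symbols}}

It suffices to construct a dual family of homomorphisms $H(\Gamma)\to\Z$. Fix $g_0\in\Gamma_0(N)$ and $r_0\in\cF_D$, and choose a multiple $M\geq3$ of $N$ with $\Gamma(M)\subset\Gamma$.

Let $r_-<r_0<r_+$ be the neighbours of $r_0$ among all rationals of denominator at most $D$. Let $t_-$ and $t_+$ be the outer triangles immediately below the arcs $(r_-,r_0)$ and $(r_0,r_+)$, and pick generic points $z_\pm\in t_\pm$. Then
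\begin{equation}\label{eq:order}
r_-<\Re z_-<r_0<\Re z_+<r_+.
\end{equation}
By Proposition~\ref{pr:connected}, there is a chain of outer triangles from $g_0t_+$ to $\gamma g_0t_-$ for some $\gamma\in\Gamma(M)$. Let $\Phi$ be the homomorphism attached to $\gamma$ by Lemma~\ref{le:pairing}. We evaluate it along a path in two parts. The first goes from $g_0z_-$ to $g_0z_+$ inside $g_0(t_-\cup\Omega\cup t_+)$, and the second follows the chain from $g_0z_+$ to $\gamma g_0z_-$.

Let $g\in\Gamma_0(N)$ and $r\in\cF_D$. The geodesics counted in $\Phi(\{g\infty,gr\})$ are the $g'(\infty,r)$ with $g'\in\Gamma g$, and each lies in the interior of the corresponding $g'\Omega$. The second part of the path meets none of them. By Lemma~\ref{le:disjoint}, the first part can meet only those with $g'\in g_0U$, that is, those of the form $g_0(\infty,r+m)$ with $m\in\Z$. By~\eqref{eq:order}, such a geodesic contributes $1$ if $r+m=r_0$, and $0$ otherwise. Since $r,r_0\in[0,1)$, the first case means that $r=r_0$ and $g'=g_0$. We have shown that
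\begin{equation}\label{eq:dual}
\Phi(\{g\infty,gr\})=\begin{cases}1&\text{if }\Gamma g=\Gamma g_0\text{ and }r=r_0,\\0&\text{otherwise,}\end{cases}
\end{equation}
as required. \qed

\subsection{Proof of Theorem~\ref{th:hecke}}

Let $r_1=0$, and $r_n=1/n$ for $2\leq n\leq D$. Let $\Phi_n:H\to\Z$ satisfy~\eqref{eq:dual} with $\Gamma=\Gamma_0(N)$ and $r_0=r_n$. By~\eqref{eq:hecke}, we have $\Phi_n(T_me)=0$ for $m<n$, and $\Phi_n(T_ne)=1$. The matrix $(\Phi_n(T_me))_{m,n\leq D}$ is thus invertible over $\Z$, and the theorem follows. \qed

\section{The rank of the Hecke translates}

In this section $N$ is prime and $\Gamma=\Gamma_0(N)$. For $r\in[0,1)$ of denominator less than $N$, we denote by $\cL(r)$ the family of oriented geodesics $g(\infty,r)$, indexed by $g\in\Gamma$.

\subsection{The geodesics near the two cusps}

Let $Wz=-1/(Nz)$ be the Fricke involution, which normalizes $\Gamma$. For $r=j/n$ in lowest terms, with $0\leq j<n<N$, define $r^*=j^*/n\in[0,1)$ by $Njj^*\equiv-1\pmod n$. The map $r\mapsto r^*$ is an involution which preserves denominators. The matrix
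$$\gamma_r:=\begin{pmatrix}(1+Njj^*)/n&j\\Nj^*&n\end{pmatrix}\in\Gamma$$
satisfies
\begin{equation}\label{eq:fricke}
\gamma_rWz=r-\frac1{Nn^2(z-r^*)}.
\end{equation}

\begin{lemma}\label{le:cusps}
The members of $\cL(r)$ which meet the region $\Im z\geq1$ are the lines $(\infty,r+m)$, $m\in\Z$, each occurring once. Moreover, $W\cL(r)$ is the family $\cL(r^*)$ with orientations reversed.
\end{lemma}

\begin{proof}
The cusp $r$ is not equivalent to $\infty$. So if $g\notin U$, both $g\infty$ and $gr$ are finite. Their distance is $n$ divided by the product of their denominators, which is at most $n/N<1$. This proves the first assertion. The second holds because $\gamma_rW$ maps $(r^*,\infty)$ to $(\infty,r)$, by~\eqref{eq:fricke}.
\end{proof}

\subsection{An intersection formula}

Let $\theta=h/b$ be in lowest terms, with $0\leq h<b<N$. Let $\iota_\theta(r)$ be the signed number of members of $\cL(r)$ crossed transversally when one descends the line $(\infty,\theta)$. For $1\leq n<N$, put
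$$I_\theta(n):=\sum_{0\leq j<n}\iota_\theta(j/n).$$

\begin{lemma}\label{le:interior}
These counts are finite. If $bn\leq N$, no member of any $\cL(j/n)$ crosses $(\infty,\theta)$, and so $I_\theta(n)=0$. If $N<bn\leq2N$, then
\begin{equation}\label{eq:I}
I_\theta(n)=\sum_{\substack{x,v\in\Z,\ xv=bn-N\\x\equiv-hN\ (\mathrm{mod}\ b)}}\sgn(x).
\end{equation}
\end{lemma}

\begin{proof}
The map $(g,j)\mapsto g\mat1j0n$ is a bijection from $\Gamma\times\{0,\dots,n-1\}$ to the set of integer matrices $\mat auwv$, up to sign, with
$$av-uw=n,\qquad N\mid w,\qquad(a,w)=1.$$
The corresponding geodesic goes from $a/w$ to $u/v$. It crosses $(\infty,\theta)$ if and only if both ends are finite and $\theta$ lies strictly between them. We then normalize $w>0$, and set $x=ab-hw$ and $y=hv-bu$, so that
$$\frac aw-\theta=\frac x{bw},\qquad\theta-\frac uv=\frac y{bv},\qquad xv+yw=bn.$$
There is a crossing exactly when $xv$ and $yw$ have the same sign, which must then be positive. Its sign is $\sgn(x)$. In particular there are finitely many crossings, and their existence requires $bn>yw\geq N$.

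If $bn\leq2N$, we must have $y=1$, $w=N$ and $xv=bn-N$. Conversely, given $x,v$ with $xv=bn-N>0$, the number $a=(x+hN)/b$ is an integer if and only if $x\equiv-hN\pmod b$. In that case $hv\equiv1\pmod b$, so $u=(hv-1)/b$ is an integer too. Finally $N\nmid bn$, so $N\nmid x$ and $(a,N)=1$. This gives~\eqref{eq:I}.
\end{proof}

\begin{proposition}\label{pr:formula}
Let $\theta=h/b$ be in lowest terms, with $0<h<b<N$. There are a homomorphism $\Phi_\theta:H\to\Z$ and an integer sequence $(P_\theta(n))_{n\geq1}$ such that $P_\theta(n+b)-P_\theta(n)$ does not depend on $n$, and
$$\Phi_\theta(\zeta_n)=P_\theta(n)+I_\theta(n)\qquad(1\leq n<N).$$
\end{proposition}

\begin{proof}
Let $\Phi_\theta$ be attached to $\gamma_\theta$ by Lemma~\ref{le:pairing}. Let $r\in[0,1)$ have denominator less than $N$, with $r\neq0,\theta$, so that also $r^*\neq0,\theta^*$. We count the crossings of $\cL(r)$ along the path
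$$i\ \longrightarrow\ \theta+i\ \longrightarrow\ \gamma_\theta W(\theta^*+i)\ \longrightarrow\ \gamma_\theta Wi\ \longrightarrow\ \gamma_\theta i.$$
By Lemma~\ref{le:cusps}, none of these five points lies on a member of $\cL(r)$.
\begin{itemize}
\item The first step is horizontal, and contributes $\1(0<r<\theta)$.
\item The second step descends the line $(\infty,\theta)$, by~\eqref{eq:fricke}. The two omitted ends of this line are $\{\theta+iy:y\geq1\}$ and $\gamma_\theta W\{\theta^*+iy:y\geq1\}$. By Lemma~\ref{le:cusps} they meet no member of $\cL(r)$. The contribution is therefore $\iota_\theta(r)$.
\item After applying $W\gamma_\theta^{-1}$, the third step goes from $\theta^*+i$ to $i$, and $\cL(r)$ becomes $\cL(r^*)$ reversed. The contribution is $\1(0<r^*<\theta^*)$.
\item After applying $\gamma_\theta^{-1}$, the last step runs along the imaginary axis. It contributes $0$, by Lemma~\ref{le:interior} with $b=1$.
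\end{itemize}
We obtain
$$\Phi_\theta(\{\infty,r\})=\1(0<r<\theta)+\1(0<r^*<\theta^*)+\iota_\theta(r)\qquad(r\neq0,\theta).$$
Let $\kappa_0$ and $\kappa_1$ be the values of the left-hand side minus the right-hand side at $r=0$ and $r=\theta$. We sum over $r=j/n$ with $0\leq j<n$. These fractions are permuted by $r\mapsto r^*$, so the claimed formula holds with
$$P_\theta(n)=\lceil n\theta\rceil+\lceil n\theta^*\rceil-2+\kappa_0+\kappa_1\1(b\mid n).$$
This sequence satisfies $P_\theta(n+b)-P_\theta(n)=b\theta+b\theta^*$.
\end{proof}

\subsection{The first non-zero value of $I_\theta$}

We say that $n$ is the \emph{leading index} of $\theta$ if $I_\theta(n)=1$ and $I_\theta(n')=0$ for all $n'<n$.

\begin{lemma}\label{le:leading}
Let $b\leq2\sqrt N$ be sufficiently large. Then $\gg b/(\log b)^2$ integers in the interval $(N/b,\,N/b+b/4)$ are leading indices of fractions of denominator $b$.
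\end{lemma}

\begin{proof}
Suppose that $x,v\geq1$ satisfy
\begin{equation}\label{eq:xv}
xv\equiv-N\pmod b,\qquad x+v<b.
\end{equation}
Then $x$ is prime to $b$, and $xv<b^2/4\leq N$. Let $n=(N+xv)/b$, which lies in the stated interval, and define $\theta=h/b$ by $hN\equiv-x\pmod b$.

Any pair $(x',v')$ occurring in~\eqref{eq:I} for some $n'\leq n$ satisfies $x'\equiv x$ and $v'\equiv v\pmod b$, and $0<x'v'\leq xv$. If $x',v'$ are positive, then $x'\geq x$ and $v'\geq v$, so that $(x',v')=(x,v)$. If they are negative, then
$$x'v'\geq(b-x)(b-v)=xv+b(b-x-v)>xv,$$
which is impossible. Hence $n$ is the leading index of $\theta$.

It remains to count the distinct products $xv$ arising from~\eqref{eq:xv}. Let $Z=b/(10\log b)$. There are $(\frac12+o(1))Z/\log b$ primes $x\in(Z/2,Z]$ not dividing $b$. For each of them, let $v\in[1,b-1]$ be the solution of $xv\equiv-N\pmod b$. If $x+v\geq b$, then the integer $x(b-v)$ is at most $Z^2$, is congruent to $N$ modulo $b$, and has $x$ as its largest prime factor. This can happen for at most
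$$Z^2/b+1=Z/(10\log b)+1$$
values of $x$. Thus at least $Z/(3\log b)$ of the primes $x$ give a solution of~\eqref{eq:xv}. For large $b$, a positive integer less than $b^2$ has at most two prime factors exceeding $Z/2$. We therefore get at least $Z/(6\log b)$ distinct products.
\end{proof}

\subsection{Proof of Theorem~\ref{th:rank}}

The class $e$ has non-zero boundary over every field, so we may assume that $N$ is large. If $X\leq6\sqrt N$, the result follows from Theorem~\ref{th:hecke}. Suppose then that $6\sqrt N<X\leq N^{2/3}$. By~\eqref{eq:hecke}, the classes $T_ne$ with $n\leq X$ span the same space as the classes $\zeta_n$ with $n\leq X$.

Let $S=2N/X$, so that $2N^{1/3}\leq S<\frac13\sqrt N$. Put
$$\Delta=\lceil8S^3/N\rceil,\qquad\cB=\{\lfloor S\rfloor+i\Delta:1\leq i\leq S/\Delta\}\subset(S,2S].$$
We have $\Delta\leq9S^3/N$, hence $S/\Delta\geq N/(9S^2)\geq1$, and
\begin{equation}\label{eq:B}
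\frac N{18S^2}\leq\#\cB\leq\frac N{8S^2}.
\end{equation}
If $b<b'$ belong to $\cB$, then $N/b-N/b'\geq N\Delta/(4S^2)\geq2S$. The intervals $(N/b,\,N/b+b/4)$, for $b\in\cB$, are therefore disjoint. They are contained in $[1,X]$, since $N/S+S/2\leq X$. By Lemma~\ref{le:leading} and~\eqref{eq:B}, there is a set $\Theta$ of fractions with denominators in $\cB$, whose leading indices are distinct and at most $X$, such that
$$\#\Theta\gg\frac N{S^2}\cdot\frac S{(\log S)^2}\gg\frac X{(\log X)^2}.$$

It suffices to show that the rows of the matrix $(\Phi_\theta(\zeta_n))_{\theta\in\Theta,\,n\leq X}$ are linearly independent over $F$. Suppose that $\lambda_\theta\in F$ satisfy
\begin{equation}\label{eq:relation}
\sum_{\theta\in\Theta}\lambda_\theta\big(P_\theta(n)+I_\theta(n)\big)=0\qquad(1\leq n\leq X),
\end{equation}
and let $P=\sum_\theta\lambda_\theta P_\theta$. By Proposition~\ref{pr:formula}, the sequence $P$ satisfies the linear recurrence with characteristic polynomial
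$$(t-1)\prod_{b\in\cB}(t^b-1).$$
This polynomial is monic, and by~\eqref{eq:B} its degree is at most $1+N/(4S)\leq N/(2S)$. For $n\leq N/(2S)$, all the numbers $I_\theta(n)$ vanish by Lemma~\ref{le:interior}, and so $P(n)=0$ by~\eqref{eq:relation}. The recurrence now forces $P(n)=0$ for every $n\geq1$.

Hence $\sum_\theta\lambda_\theta I_\theta(n)=0$ for all $n\leq X$. If some $\lambda_\theta$ were non-zero, we would reach a contradiction by evaluating this sum at the smallest leading index of such a $\theta$. This completes the proof. \qed

\section{Arithmetic applications}

For prime $N$, let $\T$ be the Hecke algebra of $S_2(\Gamma_0(N))$ over $\Z$, and let $I\subset\T$ be the annihilator of $S^e(N)$. The set of newforms with $L(f,1)\neq0$ is stable under Galois conjugation. Thus $S^e(N)$ is exactly the space of forms killed by $I$.

\subsection{Cusp forms of analytic rank zero}

\begin{lemma}\label{le:quotient}
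If $N$ is prime and $1\leq D\leq\frac c2\sqrt N$, then $T_1,\dots,T_D$ are linearly independent in $\T/(I+\ell\T)$ for every prime $\ell$.
\end{lemma}

\begin{proof}
We use the Eisenstein operator $T_2-3$, as in~\cite{Par}. The hypothesis forces $N$ to be odd, and the class $e'=(T_2-3)e=\{0,1/2\}$ lies in $H_1(X_0(N),\Z)$. For $t\in I$, the integral of every newform over $te'$ vanishes, so $te'=0$.

Suppose that $t=\sum_{n\leq m}\lambda_nT_n$ belongs to $I+\ell\T$, where $m\leq D$ and $\ell\nmid\lambda_m$. Then $te'\in\ell H$. On the other hand, $T_2T_n=T_{2n}+2T_{n/2}$, the last term being absent for odd $n$. Thus $te'$ is the sum of $\lambda_mT_{2m}e$ and of an integral combination of the $T_ne$ with $n<2m$. This contradicts Theorem~\ref{th:hecke}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:forms}]
The group $\T/I$ is free of finite rank, and by Lemma~\ref{le:quotient} the elements $T_1,\dots,T_D$ are part of a basis. So there is a homomorphism $\T/I\to\Z$ taking the value $a_n$ at $T_n$ for $n\leq D$. The pairing $(t,f)\mapsto a_1(tf)$ identifies $\Hom(\T,\Z)$ with the lattice of cusp forms with integral coefficients. The form corresponding to our homomorphism is killed by $I$, and has the required coefficients.
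\end{proof}

\subsection{Torsion points}

We use Kamienny's criterion in the following form; see~\cite{Kam,Mer} and~\cite[Section~4]{Par}. It depends on the finiteness of the group of rational points of the winding quotient~\cite{KL}.

\begin{proposition}\label{pr:kamienny}
Let $N$ and $\ell$ be distinct primes, with $\ell$ odd, and suppose that $T_1,\dots,T_d$ are linearly independent in $\T/(I+\ell\T)$. Let $K$ be a number field of degree $d$. Then there is no elliptic curve $E/K$ with a point $P\in E(K)$ of order $N$ such that, at every place above $\ell$, the curve has multiplicative reduction and $P$ specializes outside the identity component of the N\'eron model.
\end{proposition}

\begin{proof}[Proof of Corollary~\ref{co:torsion}]
Suppose that neither alternative holds. In particular $p\geq5$ and $p\neq\ell$, so the given point still has order $p$ in the special fibre at each place above $\ell$. An additive fibre has $m\ell^f$ rational points with $m\leq4$, so the reduction is multiplicative. The identity component then has $\ell^f\pm1$ rational points, and cannot contain a point of order $p$. Since $d\leq\frac c2\sqrt p$, Lemma~\ref{le:quotient} and Proposition~\ref{pr:kamienny}, with $N=p$, give a contradiction.
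\end{proof}

\subsection{Central values}

\begin{proof}[Proof of Corollary~\ref{co:values}]
By the hypothesis on $\ell$, the Hecke algebra of $H$ becomes a product of copies of $\cO$ after tensoring with $\cO$. Accordingly
$$H\otimes\cO=H_{\mathrm{Eis}}\oplus\bigoplus_fH_f,$$
where $f$ runs over the newforms and $\bigoplus_fH_f=H_1(X_0(N),\cO)$. Let $\mathfrak l$ be the maximal ideal of $\cO$. The dimension of the Hecke module generated by $e$ modulo $\mathfrak l$ is the number of components of $e$ which are non-zero modulo $\mathfrak l$. By Theorem~\ref{th:rank}, the component $e_f$ lies outside $\mathfrak lH_f$ for $\gg N^{2/3}/(\log N)^2$ newforms $f$.

For such an $f$, the element $e_f$ generates the rank one submodule of $H_f$ fixed by complex conjugation. Integration of $2\pi if(z)\,dz$ vanishes on all the other components. It maps this submodule onto $\cO\Omega_f$, and $e_f$ to $\pm L(f,1)$. Hence $L(f,1)/\Omega_f$ is a unit.
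\end{proof}

\subsection{Higher weights}

\begin{proof}[Proof of Corollary~\ref{co:weight}]
It is enough to prove independence modulo each prime $\ell$. The group $A=(\mathbb M\otimes V)_{\Gamma_0(N)}$ is finitely generated. Choose $s\geq1$ such that $\ell^{s-1}$ kills its $\ell$-primary torsion, and let $\Gamma=\Gamma_0(N)\cap\Gamma(\ell^s)$. This group acts trivially on $V/\ell^sV$.

For $r\in\cF_D$, let $\Phi_r:H(\Gamma)\to\Z$ satisfy~\eqref{eq:dual} with $g_0=1$ and $r_0=r$. The formula
$$\rho_r(\mu\otimes P)=\sum_{g\in\Gamma\backslash\Gamma_0(N)}\Phi_r(g\mu)\,gP$$
defines a homomorphism $A\to V/\ell^sV$. By the choice of $s$, it maps the torsion of $A$ into $\ell V/\ell^sV$, and so it induces a map $\bar\rho_r:H_k(N)\to V/\ell V$. For $r'\in\cF_D$, we have $\bar\rho_r(\{\infty,r'\}\otimes P)=P$ if $r'=r$, and $0$ otherwise.

Now
$$T_ne_j=\sum_{\substack{ad=n\\(a,N)=1}}\ \sum_{0\leq b<d}\{\infty,b/d\}\otimes(dX-bY)^j(aY)^{k-2-j}.$$
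Hence, for $2\leq n\leq D$, the map $\bar\rho_{1/n}$ vanishes on $T_me_j$ for $m<n$, and sends $T_ne_j$ to $(nX-Y)^jY^{k-2-j}$, which is non-zero modulo $\ell$. Since also $\bar\rho_0(T_1e_j)=X^jY^{k-2-j}\neq0$, the classes $T_1e_j,\dots,T_De_j$ are linearly independent modulo $\ell$.
\end{proof}

\begin{thebibliography}{DKSS23}

\bibitem[Arm14]{Arm}
C.~Armana, \emph{Une base explicite de symboles modulaires sur les corps de fonctions}, J. Reine Angew. Math. (2014).

\bibitem[BM23]{BM}
D.~Banerjee and P.~Majumder, \emph{Modular forms with non-vanishing central values and linear independence of Fourier coefficients}, arXiv:2307.00900.

\bibitem[DKSS23]{DKSS}
M.~Derickx, S.~Kamienny, W.~Stein, and M.~Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory \textbf{17} (2023), 267--308.

\bibitem[IS00]{IS}
H.~Iwaniec and P.~Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. \textbf{120} (2000), 155--177.

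\bibitem[Kam92]{Kam}
S.~Kamienny, \emph{Torsion points on elliptic curves over fields of higher degree}, Int. Math. Res. Not. (1992), no.~6, 129--133.

\bibitem[KL90]{KL}
V.~A. Kolyvagin and D.~Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990), 1229--1253.

\bibitem[Lub94]{Lub}
A.~Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progress in Mathematics, vol.~125, Birkh\"auser, Basel, 1994.

\bibitem[Man72]{Man}
Yu.~I. Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 19--66.

\bibitem[Mer96]{Mer}
L.~Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem[Par99]{Par}
P.~Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. \textbf{506} (1999), 85--116.

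\bibitem[Sel65]{Sel}
A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math., vol.~VIII, Amer. Math. Soc., Providence, RI, 1965, pp.~1--15.

\bibitem[Van00]{Van}
J.~M. VanderKam, \emph{Linear independence of Hecke operators in the homology of $X_0(N)$}, J. London Math. Soc. (2) \textbf{61} (2000), 349--358.

\end{thebibliography}

\end{document}
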